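\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Sobolev extension domains with prescribed exponents]{Sobolev extension domains with prescribed exponents: Monotonicity, gaps and a complete classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all subsets of $[1,\infty]$ that occur as the set of exponents $p$ for which a bounded domain in $\R^n$, $n\geq 2$, is a $W^{1,p}$-extension domain. We first show that near each exponent $1<p<\infty$ at which the extension property holds, it is inherited by larger exponents from smaller ones. We then prove Hardy inequalities with uniform constants for a family of Cantor sets and use them to destroy the extension property on a prescribed interval, or at one prescribed exponent, and nowhere else. Below the dimension, local monotonicity turns out to be the only restriction. In particular, every compact subset of $(1,n]$ is the exact set of exponents for which some bounded domain fails to be an extension domain.
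\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the way in which the Sobolev extension property of a rough domain depends on the exponent of integrability. Throughout, $n\geq 2$ and $\Omega\subset\R^n$ is a bounded domain. We write $\E(\Omega)$ for the set of all $p\in[1,\infty]$ such that each element of $W^{1,p}(\Omega)$ is the restriction of an element of $W^{1,p}(\R^n)$, and we call these $p$ the \emph{extension exponents} of $\Omega$. Uniform domains satisfy $\E(\Omega)=[1,\infty]$, \cite{Jon81}, while a well-known planar domain of Maz'ya has $\E(\Omega)=[1,2)$, see \cite{MP97}. This raises the problem of what extendability for some exponents implies about the others, that is, which sets are of the form $\E(\Omega)$. Earlier structure theorems concern either planar domains of simple topology or the range $p\geq n$. We solve the problem for arbitrary bounded domains and for the full range of exponents.

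There are \emph{three main results}. The \emph{first main result}, Theorem \ref{T:monotone}, is a \emph{local monotonicity property}. Every $p\in\E(\Omega)\cap(1,\infty)$ has a neighborhood on which the indicator function of $\E(\Omega)$ is nondecreasing. Thus extendability persists slightly above $p$, and slightly below $p$ it either holds throughout or fails throughout. The \emph{second main result}, Theorem \ref{T:gaps}, is a \emph{construction of gaps}. We remove from a cube an obstacle whose two faces touch along a Cantor set of dimension $n-b$, and we open small gates between the faces. Depending on the gates, extension fails precisely on an interval $[b,a)$ or, along a sequence of obstacles, precisely at $b$. For the other exponents $p$ the extension constants depend only on $n$, $p$ and a lower bound for $|p-b|$, so infinitely many gaps can be combined in one domain.

This leads to the \emph{third main result}, the \emph{classification} in Theorem \ref{T:main}. A set $S\subset[1,\infty]$ equals $\E(\Omega)$ for some bounded domain if and only if its indicator is nondecreasing near each point of $S\cap(1,\infty)$, its indicator is nondecreasing on $[n,\infty]$, and $S$ contains $(n,\infty]$ as soon as it contains both $\infty$ and some $p<n$. One consequence is that the extension property cannot be interpolated: for each $r\in(1,n]$ some domain admits extension for all exponents except $r$. The exceptional set may also be a Cantor set, Corollary \ref{C:examples}.

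We describe the closest earlier work. Domains with other thresholds than Maz'ya's were given in \cite{Rom93,KYZ10}; the latter article provides Jordan domains with $\E(\Omega)=[1,q)$ for any $1<q<2$. For bounded simply connected planar domains, Koskela, Rajala and Zhang showed that $\E(\Omega)\cap(1,\infty)$ is empty or one of the open intervals $(1,\infty)$, $(1,q)$ with $q\leq 2$, or $(q,\infty)$ with $q\geq 2$, \cite{KRZ15}. Their proof combines their geometric characterization for $p<2$ with that of Shvartsman for $p>2$, \cite{Shv10}. For general domains Koskela proved that an extension exponent $p\geq n$ is followed by all larger ones, \cite{Kos98}. This is the second condition in the classification. The third condition is in the spirit of the same article, and we include its short proof. Lower thresholds can be produced with removable sets, \cite{Kos99,KRZ17,BR21}, and a domain which admits extension for $p>1$ but not for $p=1$ also appears in \cite{GBR26}. A failure at the single exponent $p=n$ is caused by a sequence of narrow necks, and we regard this special case as classical. We know of no published restriction on $\E(\Omega)\cap(1,n)$ for general domains, and of no earlier description of the sets that occur.

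Several of the techniques have a history. Lipschitz truncation was used to improve exponents in \cite{Lew93} and \cite{KZ08}. Here we truncate at two distant levels, which gives information on both sides of $p$. That Hardy's inequality holds for thick sets and for thin sets, but not at the critical dimension, is known from \cite{Lew88,KZ03}, and we use pointwise estimates of the type introduced in \cite{Haj99}. That the dimension of a contact set determines an upper threshold for extension was observed for planar trees in \cite{Deh16}. The removable sets in Section \ref{S:removable} are a variant of the Cantor products in \cite{KRZ17,BR21}, arranged so that the endpoint can be prescribed.

Section \ref{S:prelim} recalls the known facts we need. Sections \ref{S:monotone} and \ref{S:above} establish the necessary conditions. Section \ref{S:gluing} explains how obstacles are assembled into a domain. The Hardy inequalities are proved in Section \ref{S:Hardy} and applied in Section \ref{S:gaps}. Section \ref{S:removable} treats the exponent $1$ and thresholds above $n$. The classification is completed in Section \ref{S:main}.

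\section{Extension domains and sharp maximal functions}\label{S:prelim}

We write $|A|$ for the Lebesgue measure of $A$ in its ambient Euclidean space, $\|\cdot\|_p$ for $L^p$-norms and $M$ for the Hardy--Littlewood maximal operator. Functions on $\Omega$ are continued by zero before $M$ is applied. Constants $C,c>0$ may change from line to line.

Let $p\in\E(\Omega)$. By the open mapping theorem extensions can be chosen with controlled norm. Hence $W^{1,p}(\Omega)$ embeds compactly into $L^p(\Omega)$, and Poincar\'e's inequality holds on $\Omega$. Subtracting the mean before extending, we see that every $u\in W^{1,p}(\Omega)$ has an extension $U\in W^{1,p}_{\mathrm{loc}}(\R^n)$ with
\begin{equation}\label{E:homog}
\|\nabla U\|_{L^p(\R^n)}\leq C\|\nabla u\|_{L^p(\Omega)}.
\end{equation}

For $u\in L^1(\Omega)$ and $x\in\Omega$ let
\[u^\sharp(x):=\sup_{r>0}\ \inf_{c\in\R}\ r^{-n-1}\int_{\Omega\cap B(x,r)}|u-c|\,dy.\]
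The map $u\mapsto u^\sharp$ is sublinear, and $u^\sharp>0$ everywhere unless $u$ is constant. Apart from textbook material we use only the following three results.

\begin{theorem}\label{T:known}\mbox{}
\begin{enumerate}
\item[(i)] \cite{HKT08}. If $\E(\Omega)$ contains a finite exponent, then
\begin{equation}\label{E:density}
|\Omega\cap B(x,r)|\geq c\,r^n,\quad x\in\Omega,\quad 0<r\leq 2\diam\Omega.
\end{equation}
\item[(ii)] \cite{Shv06,HKT08}. Let \eqref{E:density} hold and $1<p<\infty$. A function $u\in L^p(\Omega)$ is the restriction of an element of $W^{1,p}(\R^n)$ if and only if $u^\sharp\in L^p(\Omega)$.
\item[(iii)] \cite{Kos98}. If $p\in\E(\Omega)$ and $n\leq p<\infty$, then $(p,\infty)\subset\E(\Omega)$.
\end{enumerate}
\end{theorem}

We also record some standard estimates.

\begin{lemma}\label{L:sharp}
Let $p\in\E(\Omega)\cap(1,\infty)$ and $u\in L^1(\Omega)$.
\begin{enumerate}
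\item[(i)] For all Lebesgue points $x,y$ of $u$ we have $|u(x)-u(y)|\leq C|x-y|(u^\sharp(x)+u^\sharp(y))$.
\item[(ii)] If $h\geq0$ and $|u(x)-u(y)|\leq|x-y|(h(x)+h(y))$ for all $x,y$ outside a null set, then $u^\sharp\leq CMh$.
\item[(iii)] If $u\in W^{1,p}(\Omega)$, then $\|u^\sharp\|_p\leq C\|\nabla u\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(x,r)$ be the mean of $u$ over $\Omega\cap B(x,r)$. By \eqref{E:density} we have $|m(x,r)-m(x,r/2)|\leq Cru^\sharp(x)$, and $|m(x,2r)-m(y,r)|\leq Cru^\sharp(x)$ if $r=|x-y|$. Telescoping gives (i). Averaging the hypothesis of (ii) gives $\int_{\Omega\cap B(x,r)}|u-m(x,r)|\leq 4r\int_{\Omega\cap B(x,r)}h$, which proves (ii). For $U$ as in \eqref{E:homog}, Poincar\'e's inequality on balls gives $u^\sharp\leq CM|\nabla U|$, and (iii) follows.
\end{proof}

\section{Monotonicity near an extension exponent}\label{S:monotone}

\begin{theorem}\label{T:monotone}
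Let $p\in\E(\Omega)\cap(1,\infty)$. There is $\delta\in(0,p-1)$ such that for $p-\delta\leq q\leq r\leq p+\delta$ the following holds. If $u\in W^{1,r}(\Omega)$ and $u^\sharp\in L^q(\Omega)$, then $u^\sharp\in L^r(\Omega)$. In particular, $q\in\E(\Omega)$ implies $r\in\E(\Omega)$.
\end{theorem}

\begin{remark}
Both $q$ and $r$ may be smaller than $p$. This case is needed for the classification. It shows that $p$ cannot be a limit from the left of both $\E(\Omega)$ and its complement.
\end{remark}

The proof rests on an estimate between two levels whose constants do not depend on the ratio of the levels.

\begin{lemma}\label{L:levels}
Let $p\in\E(\Omega)\cap(1,\infty)$. There are constants $C,C_1\geq1$, depending only on $\Omega$ and $p$, with the following property. Let $u\in W^{1,1}(\Omega)$ and $g:=u^\sharp\in L^1(\Omega)$, and put $\Psi(\lambda):=\lambda^{p-1}\int_{\{g>\lambda\}}g$. Then $|\nabla u|\leq Cg$ a.e., and for all $\lambda>0$ and $\Lambda>C_1$,
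\begin{equation}\label{E:levels}
\int_{\{C_1\lambda<g\leq\Lambda\lambda\}}g^p\leq C\Big(\Psi(\lambda)+\Psi(\Lambda\lambda)+\int_{\{\lambda<g\leq\Lambda\lambda\}}|\nabla u|^p\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{L:sharp} (i) and McShane's theorem there is a $C\lambda$-Lipschitz function $u_\lambda$ on $\R^n$ with $u_\lambda=u$ a.e.\ on $\{g\leq\lambda\}$. If this set is null we take $u_\lambda=0$. The gradients of $u$ and $u_\lambda$ agree a.e.\ on $\{g\leq\lambda\}$, and letting $\lambda$ run through the rationals gives $|\nabla u|\leq Cg$ a.e. Write
\[u=u_\lambda+w+z,\qquad w:=u_{\Lambda\lambda}-u_\lambda,\qquad z:=u-u_{\Lambda\lambda}.\]
We have $u_\lambda^\sharp\leq C_1\lambda/2$ for a suitable $C_1$.

The function $w$ is Lipschitz. Its gradient vanishes a.e.\ on $\{g\leq\lambda\}$, equals $\nabla u-\nabla u_\lambda$ a.e.\ on $\{\lambda<g\leq\Lambda\lambda\}$ and is bounded by $C\Lambda\lambda$. Since $\lambda^p|\{g>\lambda\}|\leq\Psi(\lambda)$, Lemma \ref{L:sharp} (iii) bounds $\int_\Omega(w^\sharp)^p$ by the right hand side of \eqref{E:levels}.

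The function $z$ vanishes a.e.\ on $\{g\leq\Lambda\lambda\}$. For Lebesgue points with $g(x)>\Lambda\lambda$ and $g(x)\geq g(y)$ we have $|z(x)-z(y)|\leq C|x-y|g(x)$. So Lemma \ref{L:sharp} (ii) applies to $z$ with $h=Cg\mathbf 1_{\{g>\Lambda\lambda\}}$. The weak type $(1,1)$ estimate for $M$ and $p>1$ give
\[\int_\Omega\min(z^\sharp,\Lambda\lambda)^p\leq C\int_0^{\Lambda\lambda}t^{p-2}\,dt\int_{\{g>\Lambda\lambda\}}g\leq C\Psi(\Lambda\lambda).\]
On $\{C_1\lambda<g\leq\Lambda\lambda\}$ sublinearity yields $g\leq g/2+w^\sharp+z^\sharp$, hence $g\leq 2w^\sharp+2\min(z^\sharp,\Lambda\lambda)$. This proves \eqref{E:levels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:monotone}]
We will fix $\Lambda>C_1$ below, and we choose $0<\delta\leq(p-1)/2$ with $\Lambda^\delta\leq2$. We may assume that $u$ is not constant, so that $g=u^\sharp>0$. For $T>0$ let $\omega(t):=t^{q-p}\min(t,T)^{r-q}$. Then
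\begin{equation}\label{E:slow}
\omega(s)\leq\max(s/t,t/s)^\delta\,\omega(t),\quad s,t>0,
\end{equation}
and $I:=\int_\Omega g^p\omega(g)\leq T^{r-q}\int_\Omega g^q$ is finite.

We integrate \eqref{E:levels} against $\omega(\lambda)\,d\lambda/\lambda$ and use Tonelli's theorem and \eqref{E:slow}. The left hand side gives at least $\frac12\log(\Lambda/C_1)\,I$. On the right hand side,
\[\int_0^\infty\Psi(\lambda)\omega(\lambda)\frac{d\lambda}{\lambda}=\int_\Omega g\int_0^g\lambda^{p-2}\omega(\lambda)\,d\lambda\,dx\leq\frac{I}{p-1-\delta}\leq\frac{2I}{p-1},\]
and the term $\Psi(\Lambda\lambda)$ contributes at most twice as much. Therefore
\[\tfrac12\log(\Lambda/C_1)\,I\leq C_2I+C_2\log\Lambda\int_\Omega|\nabla u|^p\omega(g),\]
where $C_2$ depends only on $\Omega$ and $p$. We fix $\Lambda$ with $\frac12\log(\Lambda/C_1)\geq C_2+1$ and obtain $I\leq C_3\int_\Omega|\nabla u|^p\omega(g)$.

Choose $\varepsilon>0$ with $C_3\varepsilon^p=\frac12$. The set $\{|\nabla u|\leq\varepsilon g\}$ contributes at most $I/2$ to the last bound. On its complement $\varepsilon g<|\nabla u|\leq Cg$, so that $\omega(g)\leq C\omega(|\nabla u|)$ by \eqref{E:slow}. As $t^p\omega(t)\leq t^r$, we get $I\leq C\int_\Omega|\nabla u|^r$ with $C$ independent of $T$. Letting $T\to\infty$ shows $g\in L^r(\Omega)$.

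The last claim follows from $W^{1,r}(\Omega)\subset W^{1,q}(\Omega)$ and Theorem \ref{T:known} (ii).
\end{proof}

\section{Exponents above the dimension}\label{S:above}

\begin{theorem}\label{T:above}\mbox{}
\begin{enumerate}
\item[(i)] If $p\in\E(\Omega)$ and $p\geq n$, then $[p,\infty]\subset\E(\Omega)$.
\item[(ii)] If $\E(\Omega)$ contains $\infty$ and some $p\in[1,n)$, then $(n,\infty]\subset\E(\Omega)$.
\end{enumerate}
\end{theorem}

Recall that $\Omega$ is \emph{quasiconvex} if for some $L\geq1$ any $x,y\in\Omega$ can be joined in $\Omega$ by a curve of length at most $L|x-y|$. The next lemma is well known.

\begin{lemma}\label{L:qc}
If $\E(\Omega)$ meets $(n,\infty]$, then $\Omega$ is quasiconvex. If $\Omega$ is quasiconvex, then $\infty\in\E(\Omega)$.
\end{lemma}

\begin{proof}
Let $n<p\in\E(\Omega)$, let $d_\Omega$ be the inner distance and $\ell=d_\Omega(x,y)$. The function $u=(\ell-d_\Omega(x,\cdot))_+$ satisfies $|\nabla u|\leq\mathbf 1_{B(x,\ell)}$. By \eqref{E:homog} and Morrey's inequality $\ell\leq C|x-y|^{1-n/p}\ell^{n/p}$, hence $\ell\leq C|x-y|$. On a quasiconvex domain the elements of $W^{1,\infty}(\Omega)$ are bounded Lipschitz functions, and these extend.
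\end{proof}

\begin{proof}[Proof of Theorem \ref{T:above}]
Part (i) follows from Theorem \ref{T:known} (iii) and Lemma \ref{L:qc}.

For (ii) fix $q\in(n,\infty)$ and let $p^\ast=np/(n-p)$. We have $\|v\|_{p^\ast}\leq C(\|v\|_p+\|\nabla v\|_p)$ on $W^{1,p}(\Omega)$. By H\"older's inequality there is $m_0>0$ such that the term $\|v\|_p$ can be absorbed if $|\{v\neq0\}|\leq m_0$. Let $0\leq v\in W^{1,q}(\Omega)$ and $|\{v>0\}|\leq m\leq m_0$. Applying the inequality to $(v-t)_+$ gives
\[(t'-t)\,|\{v>t'\}|^{1/p^\ast}\leq C\,|\{v>t\}|^{1/p-1/q}\|\nabla v\|_q,\quad 0\leq t<t'.\]
Put $t_0=0$ and $t_{j+1}=t_j+2C(2^{-j}m)^{1/n-1/q}\|\nabla v\|_q$. By induction $|\{v>t_j\}|\leq2^{-j}m$. Since $q>n$, the continuous representative of $v$ therefore satisfies
\begin{equation}\label{E:sup}
\sup_\Omega v\leq Cm^{1/n-1/q}\|\nabla v\|_q.
\end{equation}

Now let $u\in W^{1,q}(\Omega)$ and $u(x)<u(y)$. By Lemma \ref{L:qc} the points $x,y$ are joined by a curve in $\Omega\cap\overline{B(x,R)}$, where $R=L|x-y|$. Let $B=B(x,2R)$, and let $0\leq\eta\leq1$ be a $1/R$-Lipschitz function equal to $1$ on $B(x,R)$ and to $0$ outside $B$. Divide $(u(x),u(y))$ into $k$ open intervals of equal length $2h$. One of them, $J$, satisfies $m:=|B\cap u^{-1}(J)|\leq|B\cap\Omega|/k$. The function $v=\eta\dist(u,\R\setminus J)$ takes the value $h$ on the curve. If $k\geq|\Omega|/m_0$, then \eqref{E:sup} gives
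\[h\leq Cm^{1/n-1/q}\Big(\|\nabla u\|_{L^q(B\cap\Omega)}+\frac hRm^{1/q}\Big)\leq CR^{1-n/q}\|\nabla u\|_{L^q(B\cap\Omega)}+Ck^{-1/n}h.\]
For a large $k$, independent of $u$, $x$ and $y$, the last term is absorbed, and
\[|u(x)-u(y)|\leq C|x-y|\,(M|\nabla u|^q)^{1/q}(x).\]
Replacing $u$ by $-u$ gives the same bound when $u(x)>u(y)$. Thus $u^\sharp\leq C(M|\nabla u|^q)^{1/q}$, and Theorem \ref{T:known} (i), (ii) show that $(q,\infty)\subset\E(\Omega)$. As $q>n$ was arbitrary, (ii) follows.
\end{proof}

\section{Obstacles and gluing}\label{S:gluing}

We turn to the construction of domains. Let $D:=(-9,9)^n$.

\begin{definition}\label{D:obstacle}
An \emph{obstacle} is a compact set $F\subset D$ such that $D\setminus F$ is connected. For $1\leq p<\infty$ let $\kappa_p(F)\in[1,\infty]$ be the infimum of all $\kappa$ such that every $u\in W^{1,p}(D\setminus F)$ has an extension $U\in W^{1,p}(D)$ with
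\begin{equation}\label{E:kappa}
\|\nabla U\|_{L^p(D)}\leq\kappa\|\nabla u\|_{L^p(D\setminus F)}.
\end{equation}
A family $\mathcal F$ of obstacles \emph{excludes} $p$ if there is no finite $\kappa$ such that, for all $F\in\mathcal F$, every $u\in W^{1,p}(D\setminus F)$ vanishing near $\partial D$ has an extension satisfying \eqref{E:kappa}.
\end{definition}

\begin{lemma}\label{L:gluing}
For any countable family $\mathcal F$ of obstacles there is a bounded domain $\Omega$ such that for $1\leq p<\infty$ the following hold.
\begin{enumerate}
\item[(i)] If $\sup_{F\in\mathcal F}\kappa_p(F)<\infty$, then $p\in\E(\Omega)$.
\item[(ii)] If a subfamily of $\mathcal F$ excludes $p$, then $p\notin\E(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mathcal F=\{F_1,F_2,\dots\}$ and $\sigma_j(z)=2^{-j}(e_1+z/(100n))$. The cubes $\sigma_j(\overline D)$ are disjoint, lie in $B:=B(0,1)$ and accumulate only at $0$. Hence
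\[\Omega:=B\setminus\Big(\{0\}\cup\bigcup_j\sigma_j(F_j)\Big)\]
is open and connected. Inequality \eqref{E:kappa} is invariant under the maps $\sigma_j$.

For (i) we extend $u\in W^{1,p}(\Omega)$ separately in each cube. This gives $U\in W^{1,p}_{\mathrm{loc}}(B\setminus\{0\})$ with $\nabla U\in L^p(B)$. As $n\geq2$, the truncations of $U$ are absolutely continuous on almost all coordinate lines in $B$, so they belong to $W^{1,p}(B)$. They are bounded in this space by Poincar\'e's inequality, with the mean taken over a small ball away from $0$. Thus $U\in W^{1,p}(B)$, and $U$ extends to $\R^n$.

For (ii) suppose $p\in\E(\Omega)$. If $u\in W^{1,p}(D\setminus F_j)$ vanishes near $\partial D$, then $u\circ\sigma_j^{-1}$, continued by zero, is in $W^{1,p}(\Omega)$. Now \eqref{E:homog} gives \eqref{E:kappa} with a constant independent of $j$.
\end{proof}

\section{Hardy inequalities with uniform constants}\label{S:Hardy}

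Let $d:=n-1$. We write points of $\R^n$ as $z=(x,t)\in\R^d\times\R$, identify $\R^d$ with $\R^d\times\{0\}$ and put $\varrho_A:=\dist(\cdot,A)$. The side length of a cube $Q\subset\R^d$ is $\ell(Q)$. The trace of $v\in W^{1,p}(\R^n)$ at a.e.\ $x\in\R^d$ is the value at $t=0$ of the absolutely continuous representative of $v(x,\cdot)$.

Fix $b\in(1,n]$, and set $s:=n-b\in[0,d)$ and $N_k:=2^{d\lfloor ks/d\rfloor}$. Then
\[N_{k+1}/N_k\in\{1,2^d\}\quad\text{and}\quad2^{ks-d}\leq N_k\leq2^{ks}.\]
Let $\Q_0:=\{[0,1]^d\}$. To pass from $\Q_k$ to $\Q_{k+1}$, keep all $2^d$ closed dyadic children of each cube if $N_{k+1}>N_k$, and keep one child of each cube otherwise. Thus $\Q_k$ consists of $N_k$ cubes of side $2^{-k}$. Let $K_k$ be their union and $K:=\bigcap_kK_k$. The compact set $K$ is null in $\R^d$ and meets every cube of every $\Q_k$.

Let $\G$ be any subfamily of $\bigcup_k\Q_k$. We call its members \emph{gates}. With $P:=[-1,2]^d$ we put
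\[O:=(\R^d\setminus P)\cup\bigcup_{Q\in\G}\operatorname{int}Q\quad\text{and}\quad X:=K\cup\overline O,\]
where interiors are taken in $\R^d$. Gates can accumulate only at $K$. So $X$ is the union of $K$, the gates and the closure of $\R^d\setminus P$, and $X\setminus O$ is null in $\R^d$.

Given $v\in W^{1,p}(\R^n)$ and a cube $Q\subset\R^d$ of side $\ell$, let $v_Q$ be the mean of $v$ over $Q\times(\ell,2\ell)$. We define
\[\tau_k(v):=\Big(\frac1{N_k}\sum_{Q\in\Q_k}|v_Q|^p\Big)^{1/p}.\]
These numbers are discrete versions of the $L^p$-norm of the trace of $v$ with respect to the natural $s$-dimensional measure on $K$.

\begin{proposition}\label{P:Hardy}
Let $1<p<\infty$ and $|p-b|\geq\gamma>0$. Let $v\in W^{1,p}(\R^n)$ have zero trace on $O$. If $p>b$, assume in addition that $\lim_k\tau_k(v)=0$. Then
\[\|v/\varrho_X\|_{L^p(\R^n)}\leq C(n,p,\gamma)\|v\|_{W^{1,p}(\R^n)}.\]
\end{proposition}

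\begin{remark}
The constant is independent of the gates. For $p>b$ they will be needed only for the qualitative statement $\tau_k(v)\to0$.
\end{remark}

\begin{proof}
If $Q'$ is a child of a cube $Q$ of side $\ell$, Poincar\'e's inequality gives
\begin{equation}\label{E:child}
|v_Q-v_{Q'}|\leq C\ell^{1-n/p}\|\nabla v\|_{L^p(Q\times(\ell/2,2\ell))}.
\end{equation}
If $\operatorname{int}Q\subset O$, integration along vertical lines gives
\begin{equation}\label{E:gate}
|v_Q|\leq\ell^{-d}\int_{Q\times(0,2\ell)}|\nabla v|\leq C\ell^{1-n/p}\|\nabla v\|_{L^p(Q\times(0,2\ell))}.
\end{equation}
For every Lebesgue point $z$ of $v$ with $\dist(z,Q)\leq\sqrt d\,\ell$, telescoping over balls centered at $z$ gives
\begin{equation}\label{E:point}
|v(z)-v_Q|\leq C\ell\,M|\nabla v|(z).
\end{equation}

Write $\tau_k=\tau_k(v)$ and $\beta=(p-b)/p$, and let $e_k$ be the $L^p$-norm of $\nabla v$ on $\{2^{-k-1}<t<2^{1-k}\}$. Then $\sum_ke_k^p\leq2\|\nabla v\|_p^p$. All cubes of $\Q_k$ have the same number of children in $\Q_{k+1}$, so \eqref{E:child} and Minkowski's inequality yield
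\[|\tau_{k+1}-\tau_k|\leq C\big(N_k^{-1}2^{k(n-p)}\big)^{1/p}e_k\leq C2^{-k\beta}e_k.\]
Consequently
\[2^{k\beta}\tau_k\leq C\sum_{i\geq k}2^{-(i-k)\beta}e_i\quad\text{if }p>b,\qquad
2^{k\beta}\tau_k\leq2^{k\beta}\tau_0+C\sum_{i<k}2^{(k-i)\beta}e_i\quad\text{if }p<b.\]
Since $|\beta|\geq\gamma/p$ and $\tau_0\leq\|v\|_p$, Young's inequality for sequences gives in both cases
\begin{equation}\label{E:discrete}
\sum_k\sum_{Q\in\Q_k}2^{k(p-n)}|v_Q|^p\leq\sum_k(2^{k\beta}\tau_k)^p\leq C(n,p,\gamma)\|v\|_{W^{1,p}(\R^n)}^p.
\end{equation}

If $2^{-k-1}<\varrho_K(z)\leq2^{-k}$ with $k\geq0$, then $z$ is within distance $2^{-k}$ of some $Q\in\Q_k$. For a.e.\ such $z$, \eqref{E:point} gives
\[|v(z)|/\varrho_K(z)\leq CM|\nabla v|(z)+2^{k+1}|v_Q|.\]
The points within distance $2^{-k}$ of $Q$ fill a volume of at most $C2^{-kn}$. On $\{\varrho_K>1\}$ we simply use $|v|/\varrho_K\leq|v|$. So \eqref{E:discrete} and the maximal theorem bound $\|v/\varrho_K\|_p$. This proves the claim on the set $\{\varrho_K\leq2\varrho_X\}$.

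Finally let $r:=\varrho_X(z)>0$ and $\varrho_K(z)>2r$. A point $x\in X$ nearest to $z$ has $\varrho_K(x)>r$. It lies in the closure of $\R^d\setminus P$ or in a gate, and such a gate has diameter greater than $r$ because it meets $K$. In both cases $x$ belongs to a cube $Q$ of side $r/\sqrt d$ with $\operatorname{int}Q\subset O$. By \eqref{E:point} and the first inequality in \eqref{E:gate}, $|v(z)|\leq CrM|\nabla v|(z)$ for a.e.\ such $z$. The maximal theorem completes the proof.
\end{proof}

\section{Contact sets and gaps}\label{S:gaps}

We keep the notation of Section \ref{S:Hardy}. Let $\phi$ be the restriction of $\varrho_X$ to $\R^d$, a $1$-Lipschitz function with $0\leq\phi\leq3/2$, and set
\[F(b,\G):=\{(x,t):\ x\notin O,\ |t|\leq\phi(x)\}.\]
This is an obstacle. Its complement consists of the Lipschitz graph domains $\{t>\phi\}$ and $\{t<-\phi\}$ together with $O$. The two graph domains touch along $X$ but communicate only through $O$.

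\begin{theorem}\label{T:gaps}
Let $1<b\leq n$, and let $J$ be one of the sets
\[\{b\},\qquad[b,a)\ \text{ with }b<a\leq n,\qquad[b,\infty).\]
There is a countable family $\mathcal F_J$ of obstacles such that the following hold.
\begin{enumerate}
\item[(i)] For all $F\in\mathcal F_J$ we have $\kappa_1(F)\leq C(n)$, and $\kappa_p(F)\leq C(n,p,\gamma)$ whenever $p\in(1,\infty)\setminus J$ and $|p-b|\geq\gamma>0$.
\item[(ii)] The family $\mathcal F_J$ excludes every $p\in J$.
\end{enumerate}
\end{theorem}

We prepare the proof with an upper and a lower bound, both valid for any choice of gates.

\begin{lemma}\label{L:upper}
Let $F=F(b,\G)$. Then $\kappa_1(F)\leq C(n)$. Let $1<p<\infty$ and $|p-b|\geq\gamma>0$. If $p>b$, assume that
\begin{equation}\label{E:vanish}
\lim_k\tau_k(v)=0\quad\text{for all $v\in W^{1,p}(\R^n)$ with zero trace on $O$}.
\end{equation}
Then $\kappa_p(F)\leq C(n,p,\gamma)$.
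\end{lemma}

\begin{proof}
Let $u\in W^{1,p}(D\setminus F)$, $1\leq p<\infty$. Reflection across the two Lipschitz graphs gives functions
\[u^\pm(x,t):=u\big(x,\pm(\phi(x)+|t\mp\phi(x)|)\big)\]
in $W^{1,p}((-4,4)^n)$ with $\|\nabla u^\pm\|_p\leq C\|\nabla u\|_p$ and $u^\pm=u$ on $\{\pm t>\phi\}$. For $x\in O$ we have $(u^+-u^-)(x,t)=u(x,|t|)-u(x,-|t|)$, and the vertical line through $x$ misses $F$. So $u^+-u^-$ has zero trace on $O\cap(-4,4)^d$, which contains the fixed set $(-4,4)^d\setminus P$. Fix $\eta\in C_c^\infty((-4,4)^n)$ with $\eta=1$ on $(-3,3)^n$. By Poincar\'e's inequality, $v:=\eta(u^+-u^-)$ satisfies
\[\|v\|_{W^{1,p}(\R^n)}\leq C(n,p)\|\nabla u\|_p,\]
and $v$ has zero trace on $O$.

For $\varepsilon>0$ put $\phi_\varepsilon:=\max(\phi,\varepsilon)$ and
\[\chi_\varepsilon(x,t):=\min\Big(1,\ \frac12\Big(1+\frac t{\phi_\varepsilon(x)}\Big)_+\Big),\qquad\text{so that}\qquad|\nabla\chi_\varepsilon|\leq\phi_\varepsilon^{-1}\mathbf 1_{\{|t|<\phi_\varepsilon\}}\ \text{ a.e.}\]
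As $\varepsilon\to0$, the functions $\chi_\varepsilon$ converge pointwise to a function $\chi$ which is $1$ on $\{t>\phi\}$ and $0$ on $\{t<-\phi\}$. Hence $U:=u^-+\chi v$ agrees with $u$ a.e.\ on $(-3,3)^n\setminus F$. Since $F\subset(-3,3)^n$, it suffices to show that $\chi v\in W^{1,p}(\R^n)$ with norm at most $C\|v\|_{W^{1,p}(\R^n)}$.

Let $p>1$. On $\{|t|<\phi_\varepsilon\}$ we have $\varrho_X\leq2\phi_\varepsilon$, so $|v\nabla\chi_\varepsilon|\leq2|v|/\varrho_X$. Proposition \ref{P:Hardy} bounds $\chi_\varepsilon v$ in $W^{1,p}(\R^n)$, and the claim follows by weak compactness.

Let $p=1$. For a.e.\ $x$ we have $h_\varepsilon(x):=\sup_{|t|\leq\varepsilon}|v(x,t)|\leq\sup_t|v(x,t)|\leq\int_\R|\partial_tv(x,t)|\,dt$. In particular $\|v\nabla\chi_\varepsilon\|_1\leq2\|\nabla v\|_1$. If $\varepsilon'<\varepsilon$, then $\chi_\varepsilon=\chi_{\varepsilon'}$ where $\phi>\varepsilon$, and therefore
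\[\|v\nabla\chi_\varepsilon-v\nabla\chi_{\varepsilon'}\|_1\leq4\int_{\{\phi\leq\varepsilon\}}h_\varepsilon\,dx.\]
By dominated convergence the right hand side tends to $4\int_X|v(x,0)|\,dx$. This is zero because $X\setminus O$ is null. So $\chi_\varepsilon v$ converges in $W^{1,1}(\R^n)$, with the required bound.
\end{proof}

\begin{lemma}\label{L:lower}
Let $F=F(b,\G)$, $1<p<\infty$ and $\Sigma:=\sum_{Q\in\G}\ell(Q)^{n-p}<\infty$. Put
\[Y:=[0,1]^d\setminus\Big(K\cup\bigcup_{Q\in\G}3Q\Big).\]
\begin{enumerate}
\item[(i)] There is $u\in W^{1,p}(D\setminus F)$, vanishing near $\partial D$, such that $\|\nabla u\|_p^p\leq C(n,p)(1+\Sigma)$ and every extension $U\in W^{1,p}(D)$ satisfies $\|\nabla U\|_p^p\geq\int_Y(2\varrho_K)^{1-p}\,dx$.
\item[(ii)] If $p\geq b$ and $3^d\sum_m\#(\G\cap\Q_m)/N_m\leq\frac14$, then $\int_Y\varrho_K^{1-p}\,dx=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
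For a gate $Q$ of side $\ell$ let $\psi_Q:=(1-\dist(\cdot,Q\times[-\ell,\ell])/\ell)_+$. Let $\psi:=\sup_{Q\in\G}\psi_Q$, with $\psi=0$ if there are no gates. Passing to the limit from finite maxima gives $\psi\in W^{1,p}(\R^n)$ and $\|\nabla\psi\|_p^p\leq C\Sigma$. Fix $\zeta\in C_c^\infty((-1,2)^d\times(-3,3))$ with $\zeta=1$ on $[0,1]^d\times[-2,2]$, and let
\[u:=\zeta(1-\psi)\mathbf 1_{\{t>0\}}.\]
This function vanishes near each point of $O$. Hence it belongs to $W^{1,p}(D\setminus F)$ and obeys the stated bound. For $x\in Y$ we have $u(x,t)=1$ if $\phi(x)<t<2$ and $u(x,t)=0$ if $t<-\phi(x)$. So $\int|\partial_tU(x,t)|^p\,dt\geq(2\phi(x))^{1-p}$ for a.e.\ $x\in Y$. As $\phi\leq\varrho_K$, (i) follows.

For (ii) note that any dyadic cube $Q'\subset\R^d$ of side $2^{-m}$ satisfies $|K_k\cap Q'|\leq|K_k|/N_m$ for all $k$. For $k\geq m$ this holds because $K_k$ is equally distributed among the cubes of $\Q_m$. For $k<m$ it holds because $|Q'|=|K_m|/N_m$. The hypothesis thus gives $|K_k\setminus Y|\leq\frac14|K_k|$.

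Since $s<d$, there are infinitely many $k$ with $N_{k+1}=N_k$. For these $|K_{k+1}|\leq\frac12|K_k|$, and so
\[|Y\cap(K_k\setminus K_{k+1})|\geq\tfrac14|K_k|\geq c\,2^{-k(b-1)}.\]
On $K_k$ we have $\varrho_K\leq\sqrt d\,2^{-k}$. Each of these disjoint sets therefore contributes at least $c\,2^{k(p-b)}\geq c$ to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gaps}]
By Lemma \ref{L:upper}, statement (i) follows once \eqref{E:vanish} is checked for all $p>b$ outside $J$.

For $J=[b,\infty)$ we take the single obstacle $F(b,\emptyset)$. There is nothing to check for (i), and Lemma \ref{L:lower} provides for each $p\geq b$ a function without any extension.

For $J=\{b\}$ we take the obstacles $F(b,\Q_m)$, $m\geq1$. If $k\geq m$, then \eqref{E:gate} applies to all $Q\in\Q_k$ and gives $\tau_k(v)^p\leq C2^{k(b-p)}\|\nabla v\|_p^p$. This proves \eqref{E:vanish} for $p>b$. For $p=b$ we have $\Sigma=N_m2^{-ms}\leq1$, and the set $Y=Y_m$ contains all $x\in[0,1]^d$ with $\varrho_K(x)>3\sqrt d\,2^{-m}$. Lemma \ref{L:lower} (ii), used without gates, shows that $\varrho_K^{1-b}$ is not integrable on $[0,1]^d\setminus K$. Hence $\int_{Y_m}\varrho_K^{1-b}\,dx\to\infty$, and $b$ is excluded by Lemma \ref{L:lower} (i).

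For $J=[b,a)$ with $a\leq n$ we have $s>n-a\geq0$. Put
\[m_j:=\lceil js/(n-a)\rceil\quad\text{if }a<n,\qquad m_j:=j^2\quad\text{if }a=n.\]
Then $m_j-j$ grows at least linearly, so we can fix $j_0\geq2$ with $3^d\sum_{j\geq j_0}N_j/N_{m_j}\leq\frac14$. For each $j\geq j_0$ and each $Q\in\Q_j$ we declare one cube of $\Q_{m_j}$ contained in $Q$ to be a gate. We take the single obstacle $F(b,\G)$ defined by these gates. For $b\leq p<a$ we have
\[\Sigma\leq\sum_j2^{js-m_j(n-p)}<\infty,\]
and Lemma \ref{L:lower} provides a function without any extension.

Now let $p\geq a$, $j\geq j_0$ and $Q\in\Q_j$. We sum \eqref{E:child} along the chain of cubes leading from $Q$ to its gate, and we apply \eqref{E:gate} to the gate. The boxes involved have bounded overlap and lie in $Q\times(0,2^{1-j})$. H\"older's inequality and summation over $Q$ give
\[\tau_j(v)^p\leq C\,2^{-js}\Big(\sum_{i=j}^{m_j}2^{i(n-p)/(p-1)}\Big)^{p-1}\int_{\{0<t<2^{1-j}\}}|\nabla v|^p.\]
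The factor in front of the integral is bounded in $j$. Indeed, it is $O(2^{m_j(n-a)-js})$ if $a<n$ and $O(2^{-js}j^{2(p-1)})$ if $a=n$. The integral tends to zero, which proves \eqref{E:vanish}.
\end{proof}

\section{Removable obstacles}\label{S:removable}

The preceding obstacles never exclude $p=1$, and they produce no threshold above $n$. The next statement covers both situations.

\begin{proposition}\label{P:removable}
Let $J=[1,a]$ with $a=1$ or $2\leq a<\infty$, or let $J=[1,a)$ with $2<a<\infty$. There is an obstacle $F$ which excludes every $p\in J$ and has $\kappa_p(F)=1$ for all $p\in[1,\infty)\setminus J$.
\end{proposition}

\begin{proof}
Let $\lambda_k:=2^{-k^2}$. For $k\geq1$ let $\varepsilon_k:=4^{-k}\lambda_k^{a-1}$ if $a\in J$, and $\varepsilon_k:=\lambda_k^{a-1}$ otherwise. Then $\sum_k\varepsilon_k<1$, and
\begin{equation}\label{E:eps}
\sum_k\varepsilon_k\lambda_k^{1-p}<\infty\quad\text{for }p\in J,\qquad\sup_k\lambda_k^{p-1}/\varepsilon_k<\infty\quad\text{for }p\notin J.
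\end{equation}
Start with $L_0=\ell_0=1$ and $A_0=T_0=[0,1]$. At step $k\geq1$ put $r_k:=\varepsilon_kL_{k-1}$, choose an integer power of two
\[L_k\leq\min(\ell_{k-1},\,2^{-k}\lambda_{k-1}r_k),\]
and let $\ell_k:=L_k\lambda_k/\lambda_{k-1}\leq L_k/2$. Cut $A_{k-1}$ into intervals of length $L_k$, called cells, and let $A_k$ be the union of their concentric closed subintervals of length $\ell_k$. Cut $[0,1]$ into intervals of length $L_k$, let $V_k$ be the union of their concentric open subintervals of length $\varepsilon_kL_k$, and put $T_k:=T_{k-1}\setminus V_k$.

We have $|A_k|=\lambda_k$ and $|V_k|=\varepsilon_k$. So $A:=\bigcap_kA_k$ is null and $T:=\bigcap_kT_k$ has positive measure. Let
\[F:=A\times T\times[0,1]^{n-2}.\]
Every point outside $F$ lies on a coordinate line that misses $F$, so $F$ is an obstacle. We denote the first two coordinates by $x$ and $y$.

\emph{Exponents in $J$.} Let $f_k(x):=|A_k\cap(-\infty,x]|/\lambda_k$. Both $f_k$ and $f_{k-1}$ increase by $L_k/\lambda_{k-1}$ across each cell of step $k$. So they agree outside $A_{k-1}$, and $|f_k-f_{k-1}|\leq2^{-k}r_k$. Their limit $f$ is continuous, nonconstant and locally constant outside $A$, hence not absolutely continuous. Put $\theta_0:=1$ and $\theta_k(y):=(1-\dist(y,T_{k-1})/r_k)_+$; this sequence is nonincreasing. Let
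\[u(x,y):=f_0(x)+\sum_{k\geq1}(f_k-f_{k-1})(x)\,\theta_k(y).\]
Outside $A\times T$ the sum is locally finite, so the bounded function $u$ is locally Lipschitz there. Almost everywhere we have
\[|\partial_yu|\leq1\quad\text{and}\quad\partial_xu=\sum_{k\geq0}f_k'(x)\,(\theta_k-\theta_{k+1})(y).\]

For $k\geq1$ the set $\{\theta_k\neq\theta_{k+1}\}$ is contained in $V_k\cup\{0<\dist(\cdot,T_{k-1})<r_k\}$. Since $T_{k-1}$ has at most $\sum_{i<k}1/L_i\leq2/L_{k-1}$ components, this set has measure at most $5\varepsilon_k$. By convexity and \eqref{E:eps},
\[\int_{(-9,9)^2}|\partial_xu|^p\leq18+5\sum_{k\geq1}\varepsilon_k\lambda_k^{1-p}<\infty,\quad p\in J.\]
Multiplying $u$ by a function in $C_c^\infty(D)$ which equals $1$ near $[0,1]^n$, we obtain an element of $W^{1,p}(D\setminus F)$. It has no extension to $W^{1,p}(D)$, because $F$ is null and $u(\cdot,y)=f$ for all $y\in T$.

\emph{Exponents outside $J$.} Let $u\in W^{1,p}(D\setminus F)$. It suffices to show that on almost every coordinate line $u$ agrees a.e.\ with an absolutely continuous function. Almost all coordinate lines not parallel to the $x$-axis miss $F$. For the remaining direction we may, by Fubini's theorem, assume $n=2$.

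Write $g=|\nabla u|$. For a component $I=[\alpha,\beta]$ of $A_k$ let $[u]_I(y):=u(\beta+,y)-u(\alpha-,y)$. Then $|[u]_I(y)|\leq\int_Ig(x,y)\,dx$ for a.e.\ $y\in V_k$. Let $H$ be one of the intervals of length $L_k$ into which $[0,1]$ was cut, and let $W$ be the product of the cell containing $I$ with $H$. Removing $I\times H$ from the square $W$ leaves two rectangles $R$ with side lengths in $[L_k/4,L_k]$. Let $u_R$ be the mean of $u$ on $R$. On any segment of $\partial R$ of length at least $\varepsilon_kL_k$, the mean of $|u-u_R|$ is at most
\[C\vartheta_kL_k^{1-2/p}\|g\|_{L^p(W)}.\]
Here $\vartheta_k=1$ if $p>2$, by Morrey's inequality, and $\vartheta_k=1/\varepsilon_k$ if $p\leq2$, by the trace inequality $\int_{\partial R}|u-u_R|\leq C\int_Rg$. Comparing the means of $|[u]_I|$ over $H$ and over $H\cap V_k$, we find
\[\int_H|[u]_I|\,dy\leq\frac1{\varepsilon_k}\int_{I\times(H\cap V_k)}g+C\vartheta_kL_k^{2-2/p}\|g\|_{L^p(W)}.\]
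The squares $W$ have total area $\lambda_{k-1}$. Summation and H\"older's inequality give
\[\int_0^1\sum_I|[u]_I|\,dy\leq\big(\lambda_k^{p-1}/\varepsilon_k\big)^{1/p}\|g\|_{L^p(A_k\times V_k)}+C\vartheta_k\lambda_{k-1}^{1-1/p}\|g\|_p.\]
The first term tends to zero by \eqref{E:eps} and $|A_k\times V_k|\to0$. So does the second, since $p\leq2$ occurs only for $a=1$, in which case $\vartheta_k=4^k$.

Along a subsequence we thus have $\sum_I|[u]_I(y)|\to0$ for a.e.\ $y\in[0,1]$. For a.e.\ such $y$, all $x_1<x_2$ outside $A$ and all large $k$,
\[u(x_2,y)-u(x_1,y)=\int_{[x_1,x_2]\setminus A_k}\partial_xu(x,y)\,dx+\sum_{I\subset[x_1,x_2]}[u]_I(y).\]
In the limit we obtain the required absolute continuity.
\end{proof}

\section{Existence of domains with prescribed exponents}\label{S:main}

We can now describe all sets of extension exponents.

\begin{theorem}\label{T:main}
Let $n\geq2$ and $S\subset[1,\infty]$. There is a bounded domain $\Omega\subset\R^n$ with $\E(\Omega)=S$ if and only if the following conditions hold.
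\begin{enumerate}
\item[(A)] Each $p\in S\cap(1,\infty)$ has a neighborhood on which $\mathbf 1_S$ is nondecreasing.
\item[(B)] The function $\mathbf 1_S$ is nondecreasing on $[n,\infty]$.
\item[(C)] If $\infty\in S$ and $S\cap[1,n)\neq\emptyset$, then $(n,\infty]\subset S$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary by Theorems \ref{T:monotone} and \ref{T:above}. Suppose that $S$ satisfies them.

Assume first that $S\cap[1,n]=\emptyset$. By (B), $S$ is empty, or $\{\infty\}$, or $(a,\infty]$ with $n\leq a<\infty$, or $[a,\infty]$ with $n<a<\infty$. The empty set is realized by a ball from which a smaller closed $(n-1)$-dimensional disc is removed, since functions may jump across the disc. The set $\{\infty\}$ is realized by the cusp $\{(x,t):0<t<1,\ |x|<t^2\}$, which is quasiconvex and violates \eqref{E:density}. In the other two cases Proposition \ref{P:removable} and Lemma \ref{L:gluing} give a domain with the correct finite exponents, and $\infty\in\E(\Omega)$ by Theorem \ref{T:above} (i).

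Assume now that $S$ meets $[1,n]$. By (B) and (C), $S$ either contains $(n,\infty]$ or is disjoint from it. The same is true for every set $\E(\Omega)$ that meets $[1,n]$. It is therefore enough to match the finite exponents.

Let $Z:=(1,\infty)\setminus S$, let $Z^\circ$ be its interior and $Z':=Z\setminus Z^\circ$, so that $Z'\subset(1,n]$. By (A), each $p\in S\cap(1,\infty)$ lies in an open interval $I$ such that $Z\cap I$ is empty or equal to $I\cap(1,p)$. Such an interval misses $Z'$. Hence $Z'$ is relatively closed in $(1,\infty)$. Choose a countable dense subset $Z''$ of $Z'$ that includes the countably many points which are isolated from the right in $Z'$.

We collect countably many subsets $J$ of $Z$ as follows.
\begin{itemize}
\item For each $b\in Z''$ we take $\{b\}$.
\item For each component $(b,a)$ of $Z^\circ$ with $b>1$ we take $[b,a)$. By (A) we have $b\notin S$, hence $b\in Z'$.
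\item If $Z^\circ$ has a component $(1,a)$, we take the sets $[b_i,a)$ for a sequence $b_i\downarrow1$ in $(1,\min(a,n))$.
\end{itemize}
Since $(n,\infty)$ is contained in $Z$ or disjoint from it, we always have $a\leq n$ or $a=\infty$. So Theorem \ref{T:gaps} applies to each of these sets. Let $\mathcal F$ be the union of the families $\mathcal F_J$. If $1\notin S$, add to it the obstacle of Proposition \ref{P:removable} for the set $\{1\}$. Let $\Omega$ be the domain given by Lemma \ref{L:gluing}.

Let $p\in S$ be finite. Then $p$ lies in none of the sets $J$. Their left endpoints belong to $Z'\cup\{b_i:i\geq1\}$, a relatively closed subset of $(1,\infty)$ which misses $S$. So either $p=1$, or $p$ has positive distance from all left endpoints. Theorem \ref{T:gaps} (i) and Proposition \ref{P:removable} give $\sup_{F\in\mathcal F}\kappa_p(F)<\infty$, and $p\in\E(\Omega)$.

Let $p\notin S$ be finite. If $p=1$ or $p\in Z^\circ\cup Z''$, a subfamily of $\mathcal F$ excludes $p$, so $p\notin\E(\Omega)$. Otherwise $p\in Z'\setminus Z''$. Then $p$ is a limit from the right of points of $Z''$, none of which belongs to $\E(\Omega)$. Theorem \ref{T:monotone} shows that $p\notin\E(\Omega)$.
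\end{proof}

\begin{corollary}\label{C:examples}
Let $n\geq2$.
\begin{enumerate}
\item[(i)] For every relatively closed set $Z\subset(1,n]$ there is a bounded domain with $\E(\Omega)=[1,\infty]\setminus Z$.
\item[(ii)] For $1<a<b\leq n$ there are bounded domains with $\E(\Omega)=[a,b)$ and with $\E(\Omega)=(a,b)$.
\item[(iii)] For any bounded domain, $\E(\Omega)\cap(1,\infty)$ is a countable union of intervals of the form $(a,b)$ or $[a,b)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The sets in (i) and (ii) satisfy (A), (B) and (C). By (A), no component of $\E(\Omega)\cap(1,\infty)$ has a largest element, which gives (iii).
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The extension in Lemma \ref{L:upper} is linear in $u$ and independent of $p$, and the one in Proposition \ref{P:removable} is the identity. For the domains constructed above, a single bounded linear operator therefore serves all finite $p\in S$. For $p=\infty$ one can use Whitney's operator. So Theorem \ref{T:main} remains true if $\E(\Omega)$ is defined by the existence of a bounded linear extension operator.
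\item[(ii)] We impose no condition on the topology of $\Omega$. By \cite{KRZ15}, far fewer sets occur for simply connected planar domains. We do not determine which sets occur for topological balls in dimensions $n\geq3$, or for Sobolev spaces of higher order.
\end{enumerate}
\end{remark}

\begin{thebibliography}{HKT08}

\bibitem[BR21]{BR21}
U.~Bindini and T.~Rajala.
\newblock Removability of product sets for Sobolev functions in the plane.
\newblock arXiv:2111.03381, 2021.

\bibitem[Deh16]{Deh16}
T.~Deheuvels.
\newblock Sobolev extension property for tree-shaped domains with self-contacting fractal boundary.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 15:209--247, 2016.

\bibitem[GBR26]{GBR26}
M.~Garc\'ia-Bravo and T.~Rajala.
\newblock Extension properties of planar subsets supporting a weak $(1,1)$-Poincar\'e inequality.
\newblock arXiv:2609.07790, 2026.

\bibitem[Haj99]{Haj99}
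P.~Haj{\l}asz.
\newblock Pointwise Hardy inequalities.
\newblock {\em Proc. Amer. Math. Soc.}, 127:417--423, 1999.

\bibitem[HKT08]{HKT08}
P.~Haj{\l}asz, P.~Koskela, and H.~Tuominen.
\newblock Sobolev embeddings, extensions and measure density condition.
\newblock {\em J. Funct. Anal.}, 254:1217--1234, 2008.

\bibitem[Jon81]{Jon81}
P.W. Jones.
\newblock Quasiconformal mappings and extendability of functions in Sobolev spaces.
\newblock {\em Acta Math.}, 147:71--88, 1981.

\bibitem[Kos98]{Kos98}
P.~Koskela.
\newblock Extensions and imbeddings.
\newblock {\em J. Funct. Anal.}, 159:369--383, 1998.

\bibitem[Kos99]{Kos99}
P.~Koskela.
\newblock Removable sets for Sobolev spaces.
\newblock {\em Ark. Mat.}, 37:291--304, 1999.

\bibitem[KRZ15]{KRZ15}
P.~Koskela, T.~Rajala, and Y.R.-Y. Zhang.
\newblock A geometric characterization of planar Sobolev extension domains.
\newblock arXiv:1502.04139, 2015.

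\bibitem[KRZ17]{KRZ17}
P.~Koskela, T.~Rajala, and Y.R.-Y. Zhang.
\newblock A density problem for Sobolev spaces on Gromov hyperbolic domains.
\newblock {\em Nonlinear Anal.}, 154:189--209, 2017.

\bibitem[KYZ10]{KYZ10}
P.~Koskela, D.~Yang, and Y.~Zhou.
\newblock A Jordan Sobolev extension domain.
\newblock {\em Ann. Acad. Sci. Fenn. Math.}, 35:309--320, 2010.

\bibitem[KZ03]{KZ03}
P.~Koskela and X.~Zhong.
\newblock Hardy's inequality and the boundary size.
\newblock {\em Proc. Amer. Math. Soc.}, 131:1151--1158, 2003.

\bibitem[KZ08]{KZ08}
S.~Keith and X.~Zhong.
\newblock The Poincar\'e inequality is an open ended condition.
\newblock {\em Ann. of Math. (2)}, 167:575--599, 2008.

\bibitem[Lew88]{Lew88}
J.L. Lewis.
\newblock Uniformly fat sets.
\newblock {\em Trans. Amer. Math. Soc.}, 308:177--196, 1988.

\bibitem[Lew93]{Lew93}
J.L. Lewis.
\newblock On very weak solutions of certain elliptic systems.
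\newblock {\em Comm. Partial Differential Equations}, 18:1515--1537, 1993.

\bibitem[MP97]{MP97}
V.G. Maz'ya and S.V. Poborchi.
\newblock {\em Differentiable Functions on Bad Domains}.
\newblock World Scientific, 1997.

\bibitem[Rom93]{Rom93}
A.S. Romanov.
\newblock On the extension of functions that belong to Sobolev spaces.
\newblock {\em Siberian Math. J.}, 34:723--726, 1993.

\bibitem[Shv06]{Shv06}
P.~Shvartsman.
\newblock Local approximations and intrinsic characterization of spaces of smooth functions on regular subsets of $\mathbb{R}^n$.
\newblock {\em Math. Nachr.}, 279:1212--1241, 2006.

\bibitem[Shv10]{Shv10}
P.~Shvartsman.
\newblock On Sobolev extension domains in $\mathbb{R}^n$.
\newblock {\em J. Funct. Anal.}, 258:2205--2245, 2010.

\end{thebibliography}
\end{document}
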